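\documentclass[11pt]{article}
\usepackage{fullpage,microtype,booktabs}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[algo2e,ruled,vlined]{algorithm2e}
\usepackage{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathsf{E}}
\renewcommand{\Pr}{\mathsf{Pr}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Adv}{\mathsf{Adv}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\est}{\mathsf{est}}
\newcommand{\one}{\mathbf{1}}

\title{The Price of Merging:\\ Tight Space Bounds for Cardinality Estimation under Adaptive Inputs}
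\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cardinality sketches can be merged because they share their randomness, and the known adaptive attacks exploit this sharing. Those attacks assume a fixed sketch map. For a single stream the assumption is essential: algorithms that keep state and refresh their randomness are robust in polylogarithmic space. We show that no such remedy exists once sets can be merged, and we determine the cost.

Consider $T$ sets under adaptive insertions, merges and size estimates, where a merged set combines at most $t$ of the original sets. For every fixed $t\ge2$ and small enough constant error, the optimal memory is $\tilde\Theta(T^{3/2-1/(2t)})$ bits, whereas $\tilde O(T)$ bits suffice for non-adaptive inputs. The lower bound is unconditional and holds for \emph{every} data structure, including those that compress sets jointly, change hash functions and learn from past queries. It comes from one efficient attack, which defeats $k$ bits per set with $O(k^{2t/(t-1)})$ estimates. A new wrapper matches the attack. In particular, the quadratic barrier can be beaten by a polynomial factor for each fixed $t$, and it reappears for all data structures as $t$ grows.
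\end{abstract}

\section{Introduction}

A library of cardinality sketches offers three operations: insert a key into a set, merge two sets, and estimate the size of a set~\citep{FM85,BJKST02,FFGM07}. When the operations are fixed in advance, a polylogarithmic number of bits per set is enough. The standard design samples one hash function and uses it for all sets, so that any two of them can later be merged.

When operations may depend on earlier estimates, the estimates leak the hash function. The robustness wrapper of \citet{HKMMS20} limits the leak and supports $r$ adaptive estimates with $\tilde O(\sqrt r)$ bits per set. \citet{AC24} proved that this quadratic relation cannot be improved for MinHash sketches, whatever estimator is used. \citet{CNSSS24} extended the attack to general composable and linear sketch maps.

These are theorems about a design: a map is sampled once, and each set is seen only through that map. Other designs can do far better. A single set can be tracked robustly in polylogarithmic space by switching between sketches~\citep{BJWY22}. Recently \citet{GLWYZ26a,GLWYZ26b} achieved this even with deletions, where linear sketches provably fail, by drawing fresh randomness and learning from past queries. A system that stores many sets has still more options. It can give each set its own hash functions, rotate them, move memory between sets, or compress several sets together. This leads to the question studied here:
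\begin{quote}
\emph{Is the polynomial cost of adaptivity a cost of fixed sketch maps, or is it a cost of merging?}
\end{quote}

\subsection*{Contributions and Overview}

We show that it is a cost of merging. The data structure maintains $T$ sets, and we restrict nothing but its total memory. The \emph{weight} of a set is the number of original sets that were merged to form it. Section~\ref{sec:prelim} gives the formal model.

\begin{theorem}[Space complexity]\label{thm:main}
Fix an integer $t\ge 2$ and a relative error $0<\epsilon\le 2^{-t-9}$. Consider $T$ sets over a universe of size $N$, merges up to weight $t$, and $r$ adaptive estimates. Assume that $N\ge\sqrt T$, that $N,r\le T^{O(1)}$, and that $\min\{T,r\}$ exceeds a constant depending on $t$. The least memory that keeps all estimates accurate with probability $2/3$ is
\[
\tilde\Theta\Big(T\cdot\min\{T,r\}^{\frac12-\frac1{2t}}\Big)\quad\text{bits}.
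\]
If merges are unrestricted, $r\ge T$, and $\epsilon\to0$ with $\epsilon\ge T^{-o(1)}$, the least memory is $T^{3/2\pm o(1)}$ bits.
\end{theorem}

Ignoring logarithmic factors, the first few cases are as follows. The last row assumes that there are enough sets for the attack to be carried out.
\begin{center}
\begin{tabular}{lccccc}
\toprule
Largest weight $t$ & $1$ (no merges) & $2$ & $3$ & $4$ & $\to\infty$\\
\midrule
Total memory when $r\ge T$ & $T$ & $T^{5/4}$ & $T^{4/3}$ & $T^{11/8}$ & $T^{3/2}$\\
Estimates supported by $k$ bits per set & superpolynomial & $k^4$ & $k^3$ & $k^{8/3}$ & $k^2$\\
\bottomrule
\end{tabular}
\end{center}

\begin{itemize}
\item In Sections~\ref{sec:setup} and~\ref{sec:attack} we give an attack on every data structure that uses $kT$ bits in total. It runs in polynomial time, sees only the estimates, and never deletes a key. It makes $O(k^{2t/(t-1)})$ estimates and forces a third of them to be wrong. The memory bound is used at a single moment, after which the data structure may have unlimited memory.

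\item In Section~\ref{sec:ext} we derive two consequences. Estimating the union size of \emph{two} out of $T$ growing sets already needs $\Omega(T^{5/4})$ bits. This separates adaptive from non-adaptive space for a basic estimation task on insertion-only streams. If sets are combined by symmetric difference, then $O(k^2)$ estimates defeat every data structure at one fixed accuracy.

\item In Section~\ref{sec:upper} we give a matching wrapper around ordinary sketches. Each set keeps sketches under a small secret subset of a large pool of hash functions. Any $t$ sets still have a few hash functions in common, and the attacker does not know which.
\end{itemize}

The error in Theorem~\ref{thm:main} shrinks with $t$. For unrestricted unions at one fixed small $\epsilon$, our bounds place the exponent between $3/2-O(1/\log(1/\epsilon))$ and $3/2$, and we do not close this gap. The constants in the attack are large and are not optimized.

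\section{Related Work}

The closest results are the attacks of \citet{AC24} and \citet{CNSSS24}. The first version of the latter work gives a quadratic attack on monotone composable maps and a quartic one in general; its revision removes the monotonicity restriction. Linear sketches are attacked by \citet{HW13}, \citet{GLWYZ24} and \citet{CS26}. Against a fixed map, the quadratic attacks are sharper than ours, since they need only a fixed accuracy. They do not bound the memory of a general data structure. Each query in the attacks on composable maps is a single set, and a data structure can answer it with a new hash function. \citet{CSS25} exceed the quadratic bound when each key occurs in few queries. Our wrapper places no limit on the reuse of keys.

For unrestricted streaming algorithms, \citet{KMNS21} proved an exponential separation between adaptive and non-adaptive space for an estimation problem constructed for that purpose. \citet{CGS22} proved a separation for graph coloring, a search problem whose outputs reveal much of the algorithm's state. \citet{DSWZ23} proved space lower bounds for adaptive data analysis under cryptographic assumptions.

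Our attack combines several known tools. Sampling at a random rate and scoring keys by their correlation with the response is the fingerprinting method~\citep{Tardos03,HU14,SU15}, which \citet{AC24} brought to cardinality sketches. We update the query distribution by online gradient descent~\citep{Zinkevich03}; \citet{CS26} also drive an attack by online learning. The use of hypercontractivity to show that a short message says little about random parities comes from hidden matching and hypermatching lower bounds~\citep{GKKRW07,VY11}. The new step is to identify, for an arbitrary encoding, a set of keys whose scores stay small throughout the interaction (Lemmas~\ref{lem:heavy}--\ref{lem:scores}).

Our wrapper protects hash functions with differential privacy, following \citet{HKMMS20}, and answers from a hidden subsample, following \citet{Blanc23}. Obtaining common indices from independent random choices is familiar from private-coin simultaneous protocols~\citep{Ambainis96}. The privacy proof is a special case of concurrent composition~\citep{VW21}, which we prove directly.

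\section{Preliminaries}\label{sec:prelim}

We use the operations of mergeable summaries~\citep{ACHPWY12}, but we do not require each set to have its own summary.

\begin{problem}[Mergeable counting]\label{prob:main}
There are $T$ initially empty subsets of $[N]$, each of weight $1$. An attacker issues the following operations, naming sets by their identifiers.
\begin{itemize}
\item $\textsc{Insert}(U,x)$ adds the key $x$ to $U$. The key may already be present.
\item $\textsc{Merge}(U,U')$ replaces two sets by their union. Its weight is the sum of their weights and must be at most $t$.
\item $\textsc{Estimate}(U)$ returns a number, which is \emph{accurate} if it differs from $|U|$ by at most $\epsilon|U|$.
\end{itemize}
The attacker issues at most $r$ estimates. Each operation may depend on all earlier responses.
\end{problem}

A data structure uses $kT$ bits, or \emph{$k$ bits per set}, if it has at most $2^{kT}$ memory states between operations. In the lower bound it also has free access to an unlimited secret random string. In the upper bound all stored randomness is charged. The notation $\tilde O$ hides factors polynomial in $1/\epsilon$ and $\log(NTr/\delta)$, where $\delta$ is the failure probability. Logarithms are to base $2$.

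We rely on three standard facts. For $f:\{\pm1\}^Q\to\mathbb R$, let $\hat f(J)=\E_y[f(y)\prod_{i\in J}y_i]$, where $y$ is uniform.

\begin{lemma}[Level-$t$ inequality; \citealp{KKL88}]\label{lem:level}
If $0\le f\le 2^d$, $\E f=1$ and $d\ge t$, then $\sum_{|J|=t}\hat f(J)^2\le(4d/t)^t$.
\end{lemma}
\begin{proof}
The hypercontractive inequality \citep[Chapter~9]{ODonnell14} states that $\sum_J\lambda^{|J|}\hat f(J)^2\le\|f\|_{1+\lambda}^2$ for $\lambda\in[0,1]$. Since $\E f^{1+\lambda}\le2^{d\lambda}$, the right side is at most $2^{2d\lambda}$. Take $\lambda=t/d$.
\end{proof}

\begin{lemma}[Base sketch; \citealp{BJKST02}]\label{lem:base}
For $\beta\in(0,1)$ there is a sketch $\sk_h(U)$ of $O(\beta^{-2}\log N)$ bits, with a random seed $h$ of $O(\log N)$ bits, that supports insertions and unions under a common seed. It yields an estimate $\est_h(U)$ such that $\Pr_h[\,|\est_h(U)-|U||>\beta|U|\,]\le0.01$ for every fixed $U$.
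\end{lemma}

An algorithm on a sequence $(h_1,\dots,h_P)$ is \emph{$(\epsilon_0,\delta_0)$-differentially private} if changing one entry takes an output event of probability $q$ to one of probability at most $e^{\epsilon_0}q+\delta_0$.

\begin{lemma}[Generalization; \citealp{BNSSSU21}]\label{lem:gen}
Let $0<\epsilon_0<1/3$, $0<\delta_0<\epsilon_0/4$ and $P\ge\epsilon_0^{-2}\log(4\epsilon_0/\delta_0)$. Suppose an $(\epsilon_0,\delta_0)$-differentially private algorithm receives $P$ i.i.d.\ samples and outputs a predicate. Except with probability $\delta_0/\epsilon_0$, the sample mean of the predicate is within $18\epsilon_0$ of its population mean.
\end{lemma}

\section{Attack Setup Against Arbitrary Data Structures}\label{sec:setup}

The attacker uses the keys $[2n]$. It first fills the sets according to a uniformly random matrix $X\in\{\pm1\}^{T\times2n}$: set $i$ receives key $x$ when $X_{i,x}=-1$. The column $X_x\in\{\pm1\}^T$ records which sets contain $x$.

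In round $j$ the attacker merges a random group $J_j$ of $t$ unused sets. It then inserts the keys $x$ with $V_{j,x}=-1$, where
\[
V_{j,x}=W_{j,x}B_{j,x},\qquad W_{j,x}=\prod_{i\in J_j}X_{i,x},
\]
and the $B_{j,x}$ are biased random signs. A key is missing from the resulting set exactly when it is missing from all $t$ sets and $B_{j,x}=+1$. The cardinality therefore reveals the average bias of the signs. However, the data structure sees $B_{j,x}$ only after multiplication by the parity $W_{j,x}$. To benefit from key $x$, it must remember something about $x$ that involves all $t$ sets, and these were chosen after it compressed $X$.

We analyze the attack against an opponent that is stronger than any data structure.

\begin{definition}[Responder]\label{def:responder}
A \emph{responder with $k$ bits per set} maps $X$ to a state $\sigma$ that takes at most $2^{kT}$ values. In round $j$ it returns $a_j=\pi_j(V_j)\in\{\pm1\}$, where the map $\pi_j$ may depend arbitrarily on $\sigma$, on $J_1,\dots,J_j$, and on $V_1,\dots,V_{j-1}$. All its choices may also depend on a random string that is independent of the attacker's coins.
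\end{definition}

The operations of round $j$ are determined by $(J_j,V_j)$. Hence a data structure with $k$ bits per set, followed by a threshold on its estimates, is such a responder.

\section{Adaptive Attack on Arbitrary Data Structures}\label{sec:attack}

The attack is Algorithm~\ref{alg:attack}. After loading the sets, the attacker selects a random half $S$ of the keys. It keeps a vector $u_j$ in the polytope
\[
\mathcal K=\Big\{u\in[0,1]^S:\ \sum_{x\in S}u_x=n/2\Big\},
\]
and we set $u_{j,x}=0$ for $x\notin S$. In round $j$ the sign of key $x$ has mean $\theta_ju_{j,x}$, for a hidden random $\theta_j$. Keys whose signs correlate with the response receive high scores, and the attacker moves the bias away from them.

\begin{algorithm2e}[t]
\caption{\texttt{Parity Attacker}}\label{alg:attack}
\small\DontPrintSemicolon
\KwIn{$T,t,n,r$}
Draw $X\in\{\pm1\}^{T\times2n}$ uniformly; insert $x$ into set $i$ whenever $X_{i,x}=-1$\tcp*{load}
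Draw $S\subset[2n]$ uniformly with $|S|=n$; set $u_{1,x}\gets1/2$ for $x\in S$\;
$A\gets(2-2^{-t})n$\;
\For{$j=1,\dots,r$}{
Draw a uniform group $J_j$ of $t$ unused sets, and $\theta_j$ uniformly from $[-\frac12,\frac12]$\;
Draw independent signs $B_{j,x}$ with means $\theta_ju_{j,x}$, for $x\in[2n]$\;
Merge the sets in $J_j$ and insert every $x$ with $V_{j,x}=-1$; call the result $U_j$\;
$a_j\gets+1$ if $\textsc{Estimate}(U_j)<A$, and $a_j\gets-1$ otherwise\;
$g_{j,x}\gets a_j\,(\frac12-|\theta_j|)\,B_{j,x}/(1+\theta_ju_{j,x}B_{j,x})$ for $x\in S$\tcp*{score keys}
$u_{j+1}\gets$ Euclidean projection of $u_j-g_j/\sqrt r$ onto $\mathcal K$\tcp*{move the bias}
}
\end{algorithm2e}

\begin{theorem}[Utility of Algorithm~\ref{alg:attack}]\label{thm:attack}
For all $t\ge2$ and $k\ge1$ there are parameters
\[
n=O\big(k^{t/(t-1)}+2^{4t}\big),\qquad r=O\big(k^{2t/(t-1)}+2^{8t}\big),
\]
with absolute implied constants and $2n\le\sqrt r$, such that the following holds for all $T\ge2tr$. Against any data structure with $k$ bits per set, with probability at least $0.99$, more than $r/3$ of the estimates have relative error larger than $2^{-t-9}$.
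\end{theorem}

\subsection{Proof Overview}

The theorem follows from two lemmas, proved in Appendix~\ref{app:attack}. The first says that an accurate estimate usually reveals the sign of $\theta_j$. The second says that no responder can predict this sign. Throughout,
\[
\kappa=10^{-5},\qquad \Adv=\frac1r\sum_{j=1}^ra_j\sgn\theta_j .
\]

\begin{lemma}[The cardinality follows the bias]\label{lem:card}
If $t\le n$, $r\ge4n^2$ and $T\ge2tr$, then in every round $|U_j|=A-2^{-t}n\theta_j/4+\Delta_j$, where $\E\Delta_j^2\le4n^{3/2}$.
\end{lemma}

\begin{lemma}[The responses do not follow the bias]\label{lem:game}
Let $t\ge2$ and $k\ge1$. Let $n\ge(68k/\kappa^2)^{t/(t-1)}$ be even, $r\ge(2n/\kappa)^2$ and $T\ge2tr$. Every responder with $k$ bits per set has $\E[\max\{\Adv,0\}]\le3\kappa$.
\end{lemma}

The idea behind Lemma~\ref{lem:game} is as follows. The responder has $O(kT/n)$ bits per key. With $\gamma=\Theta(k/n)$, call a key of $S$ \emph{light} if the state reveals at most $\gamma T$ bits about its column, even given all other columns in $S$. Most keys of $S$ are light. It matters here that $S$ is chosen after the state. For example, the entrywise product of all $2n$ columns costs only $T$ bits, yet it determines each column from all the others.

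For a light key, the parity of a random group of $t$ sets has mean squared bias $O(\gamma)^t$. The light keys together therefore contribute at most $\sqrt{n\cdot O(\gamma)^t}$ to the expected score in a round. This is small when $n\gg k^{t/(t-1)}$. After $O(n^2)$ rounds, gradient descent has done almost as well as if it had placed all the bias on light keys from the start.

\begin{proof}[Proof of Theorem~\ref{thm:attack}]
Let $n$ be the least even integer that is at least both $(68k/\kappa^2)^{t/(t-1)}$ and $16^{t+8}/\kappa^2$. Let $r=(2n/\kappa)^2$. Call round $j$ \emph{clear} if $|\theta_j|\ge1/16$ and $|\Delta_j|\le2^{-t-7}n$.

In a clear round, $|U_j|$ is at distance at least $2^{-t-7}n$ from $A$, and it is below $A$ exactly when $\theta_j>0$. Since $|U_j|\le 2n$, an estimate with relative error at most $2^{-t-9}$ has absolute error at most $2^{-t-8}n$. Such an estimate gives $a_j=\sgn\theta_j$.

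By Lemma~\ref{lem:card}, $\Pr[|\Delta_j|>2^{-t-7}n]\le4^{t+8}/\sqrt n\le\kappa$. Except with probability $0.001$, this event occurs in at most $1\%$ of the rounds. The events $|\theta_j|<1/16$ are independent and have probability $1/8$. Except with probability $0.001$, they occur in at most $13.5\%$ of the rounds. By Lemma~\ref{lem:game}, $\Adv\le0.02$ except with probability $0.0015$, and then $a_j\ne\sgn\theta_j$ in at least $49\%$ of the rounds. Outside these three exceptions, at least $34.5\%$ of the rounds are clear and have $a_j\neq\sgn\theta_j$.
\end{proof}

\subsection{Consequences}\label{sec:ext}

\begin{corollary}[Unions of two sets]\label{cor:pairs}
Consider an insertion-only stream of pairs $(i,x)\in[T]\times[T]$, with repetitions allowed, where $(i,x)$ adds key $x$ to set $i$. Any algorithm that, with probability $2/3$, answers $T$ adaptive queries for the union size of two sets with relative error $2^{-11}$ uses $\Omega(T^{5/4})$ bits. For non-adaptive streams and queries, $\tilde O(T)$ bits suffice.
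\end{corollary}
\begin{proof}
Run the attack with $t=2$ and $k$ a small constant multiple of $T^{1/4}$. Instead of merging the two sets, insert the new keys into the one with the smaller index and query the pair. The algorithm is still a responder, so the proof of Theorem~\ref{thm:attack} applies. For the upper bound, take the median of $O(\log T)$ base sketches.
\end{proof}

The dependence of the error on $t$ arises because only a $2^{-t}$ fraction of the keys can be missing from the union. It disappears if sets are combined by symmetric difference.

\begin{corollary}[Quadratic attack at fixed accuracy]\label{cor:xor}
Suppose that \textsc{Merge} takes the symmetric difference, that \textsc{Insert} toggles membership, and that weights are unrestricted. There is an absolute constant $C$ such that, for $k\ge2$ and $T\ge Ck^2\log k$, an attack with $O(k^2)$ estimates defeats every data structure with $k$ bits per set: with probability at least $0.99$, more than a third of the estimates have relative error larger than $2^{-9}$.
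\end{corollary}
\begin{proof}
Take $t=\lceil\log k\rceil+1$, so that $k^{t/(t-1)}\le2k$. Take the least $n$ and $r$ allowed by Lemma~\ref{lem:game}, and set $A=n$. Now $U_j=\{x:B_{j,x}=-1\}$. Thus $|U_j|=A-n\theta_j/4+\Delta_j$ with $\E\Delta_j^2\le n/2$, and $\Pr[|\Delta_j|>2^{-7}n]\le\kappa$. The proof of Theorem~\ref{thm:attack} applies with $2^{-t}$ replaced by $1$.
\end{proof}

This is optimal up to logarithmic factors. The wrapper of \citet{HKMMS20}, applied to a linear sketch of Hamming weight over $\mathbb F_2$~\citep{KOR00}, uses $\tilde O(\sqrt r)$ bits per set. Remark~\ref{rem:moments} extends the attack to other frequency statistics.

\section{A Matching Data Structure}\label{sec:upper}

Algorithm~\ref{alg:wrapper} uses a pool of $P$ seeds for the base sketch, with error $\beta=\epsilon/3$. It compares cardinalities with the thresholds $A_\ell=(1+\beta)^\ell$. For a large absolute constant $C$, its parameters are
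\[
\Lambda=\lceil\log_{1+\beta}N\rceil,\quad K=\Lambda\min\{2T,r\},\quad s=\Big\lceil C\log\frac{2Kr}\delta\Big\rceil,\quad p=\frac1{4s\lceil\sqrt K\rceil},\quad P=\frac sp .
\]
A set keeps its identity under insertions, and a merge creates a new set. For each set and each level $\ell<\Lambda$ there is a \emph{test}, which is an instance of AboveThreshold~\citep[Section~3.6]{DR14}. A test is never called again after it answers ``above''. Fewer than $2T$ sets ever exist, so at most $K$ tests are ever called. We write $\mathsf{Lap}(b)$ for the distribution on the integers with mass proportional to $e^{-|z|/b}$ at $z$.

\begin{algorithm2e}[t]
\caption{\texttt{Wrapper with Secret Lists}}\label{alg:wrapper}
\small\DontPrintSemicolon
\textbf{Setup.} Draw independent seeds $h_1,\dots,h_P$. Give each original set $U$ level $0$ and one list $\Sigma^{w,\ell}$ for every $1\le w\le t$ and $0\le\ell<\Lambda$. The list includes each $y\in[P]$ independently with probability $p^{1/w}$, and it stores $\sk_{h_y}(U)$ for every included $y$.\;
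\BlankLine
$\textsc{Insert}(U,x)$. Add $x$ to every sketch stored for $U$, and mark $U$ as nonempty.\;
\BlankLine
$\textsc{Merge}(U,U')$. Intersect corresponding lists and merge the sketches of the surviving seeds. The new set has level $0$, and it is nonempty if either input is.\;
\BlankLine
$\textsc{Estimate}(U)$. If $U$ is empty, return $0$. While the level $\ell$ of $U$ is less than $\Lambda$ and $\textsc{Test}(U,\ell)$ answers ``above'', increase the level by one. Return $A_\ell$.\;
\BlankLine
$\textsc{Test}(U,\ell)$, where $U$ has weight $w$. On the first call draw $\nu_0\sim\mathsf{Lap}(2)$. On every call draw $\nu\sim\mathsf{Lap}(4)$. Answer ``above'' if $|\{y\in\Sigma^{w,\ell}:\est_{h_y}(U)\ge A_\ell\}|+\nu\ge s/2+\nu_0$, and ``below'' otherwise.\;
\end{algorithm2e}

When $t>\log T$ we use a simpler variant. Every set stores all $P$ sketches, and each test draws its own list, at rate $p$, when it is first called.

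\begin{theorem}[Utility of Algorithm~\ref{alg:wrapper}]\label{thm:upper}
For all $t\ge1$ and $\epsilon,\delta\in(0,1)$, Problem~\ref{prob:main} can be solved with $\tilde O\big(T\cdot\min\{T,r\}^{1/2-1/(2t)}\big)$ bits. Against every attacker, all estimates are accurate with probability at least $1-\delta$.
\end{theorem}

\paragraph{Analysis Highlights}
The proof is in Appendix~\ref{app:upper}. A set of weight $w$ intersects $w$ lists of rate $p^{1/w}$, so each test uses a secret sample of about $s$ seeds. A test therefore costs each seed only $O(p)$ in privacy, and all $K$ tests together cost about $p\sqrt K$. The pool has size $\tilde O(\sqrt K)$, as in the usual wrapper. The saving is that each list holds only about a $p^{1/t}$ fraction of it, or less.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds follow from Theorem~\ref{thm:upper}. For the lower bounds, let $m=\min\{T/t,r\}$ and $k=(cm)^{(t-1)/(2t)}$, for a small absolute constant $c>0$. If $cm\ge2^{8t}$, the attack of Theorem~\ref{thm:attack} makes at most $m/2$ estimates. It therefore has enough sets, and it uses at most $\sqrt T$ keys. Hence more than $kT$ bits are necessary. For unrestricted merges, apply this bound with $t=\min\{\lfloor\log(1/\epsilon)\rfloor-9,\lfloor\sqrt{\log T}\rfloor\}$, which tends to infinity.
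\end{proof}

\section{Conclusion}

Fresh randomness and writable state make one cardinality counter robust at polylogarithmic cost. They cannot do so for a collection of mergeable counters. Pairwise merges already cost $T^{1/4}$ bits per set, and the exact exponent rises to $1/2$ with the number of sets merged.

Two questions remain. The first is the exponent for unrestricted unions at a fixed accuracy, including large approximation factors. The second concerns union queries that leave their inputs available for reuse. Our attack applies to them unchanged, but the analysis of our wrapper relies on each list serving a single test.

\begin{thebibliography}{99}\small

\bibitem[Agarwal et~al.(2012)]{ACHPWY12}
P.~K. Agarwal, G.~Cormode, Z.~Huang, J.~M. Phillips, Z.~Wei, and K.~Yi. Mergeable summaries. In \emph{PODS}, 2012.

\bibitem[Ahmadian and Cohen(2024)]{AC24}
S.~Ahmadian and E.~Cohen. Unmasking vulnerabilities: Cardinality sketches under adaptive inputs. In \emph{ICML}, 2024. arXiv:2405.17780.

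\bibitem[Ambainis(1996)]{Ambainis96}
A.~Ambainis. Communication complexity in a 3-computer model. \emph{Algorithmica}, 16(3), 1996.

\bibitem[Bar-Yossef et~al.(2002)]{BJKST02}
Z.~Bar-Yossef, T.~S. Jayram, R.~Kumar, D.~Sivakumar, and L.~Trevisan. Counting distinct elements in a data stream. In \emph{RANDOM}, 2002.

\bibitem[Bassily et~al.(2021)]{BNSSSU21}
R.~Bassily, K.~Nissim, A.~Smith, T.~Steinke, U.~Stemmer, and J.~Ullman. Algorithmic stability for adaptive data analysis. \emph{SIAM J. Comput.}, 50(3), 2021.

\bibitem[Ben-Eliezer et~al.(2022)]{BJWY22}
O.~Ben-Eliezer, R.~Jayaram, D.~P. Woodruff, and E.~Yogev. A framework for adversarially robust streaming algorithms. \emph{J. ACM}, 69(2), 2022.

\bibitem[Blanc(2023)]{Blanc23}
G.~Blanc. Subsampling suffices for adaptive data analysis. In \emph{STOC}, 2023.

\bibitem[Chakrabarti et~al.(2022)]{CGS22}
A.~Chakrabarti, P.~Ghosh, and M.~Stoeckl. Adversarially robust coloring for graph streams. In \emph{ITCS}, 2022.

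\bibitem[Cohen et~al.(2024)]{CNSSS24}
E.~Cohen, J.~Nelson, T.~Sarl\'os, M.~Singhal, and U.~Stemmer. One attack to rule them all: Tight quadratic bounds for adaptive queries on cardinality sketches. arXiv:2411.06370, 2024, and its later revision.

\bibitem[Cohen et~al.(2025)]{CSS25}
E.~Cohen, M.~Singhal, and U.~Stemmer. Breaking the quadratic barrier: Robust cardinality sketches for adaptive queries. arXiv:2502.05723, 2025.

\bibitem[Cohen and Stemmer(2026)]{CS26}
E.~Cohen and U.~Stemmer. No escape from the quadratic barrier: Adaptive attacks on linear $\ell_2$ sketches. arXiv:2610.25008, 2026.

\bibitem[Dinur et~al.(2023)]{DSWZ23}
I.~Dinur, U.~Stemmer, D.~P. Woodruff, and S.~Zhou. On differential privacy and adaptive data analysis with bounded space. In \emph{EUROCRYPT}, 2023.

\bibitem[Dwork and Roth(2014)]{DR14}
C.~Dwork and A.~Roth. The algorithmic foundations of differential privacy. \emph{Found. Trends Theor. Comput. Sci.}, 9(3--4), 2014.

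\bibitem[Flajolet et~al.(2007)]{FFGM07}
P.~Flajolet, \'E.~Fusy, O.~Gandouet, and F.~Meunier. HyperLogLog: The analysis of a near-optimal cardinality estimation algorithm. In \emph{AofA}, 2007.

\bibitem[Flajolet and Martin(1985)]{FM85}
P.~Flajolet and G.~N. Martin. Probabilistic counting algorithms for data base applications. \emph{J. Comput. Syst. Sci.}, 31(2), 1985.

\bibitem[Gavinsky et~al.(2007)]{GKKRW07}
D.~Gavinsky, J.~Kempe, I.~Kerenidis, R.~Raz, and R.~de~Wolf. Exponential separations for one-way quantum communication complexity, with applications to cryptography. In \emph{STOC}, 2007.

\bibitem[Gribelyuk et~al.(2024)]{GLWYZ24}
E.~Gribelyuk, H.~Lin, D.~P. Woodruff, H.~Yu, and S.~Zhou. A strong separation for adversarially robust $\ell_0$ estimation for linear sketches. In \emph{FOCS}, 2024.

\bibitem[Gribelyuk et~al.(2026a)]{GLWYZ26a}
E.~Gribelyuk, H.~Lin, D.~P. Woodruff, H.~Yu, and S.~Zhou. Adversarial robustness on insertion-deletion streams. In \emph{STOC}, 2026. arXiv:2602.20854.

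\bibitem[Gribelyuk et~al.(2026b)]{GLWYZ26b}
E.~Gribelyuk, H.~Lin, D.~P. Woodruff, H.~Yu, and S.~Zhou. Adversarial robustness for small frequency moments and a weak equivalence theorem for turnstile streams. arXiv:2607.06312, 2026.

\bibitem[Han(1978)]{Han78}
T.~S. Han. Nonnegative entropy measures of multivariate symmetric correlations. \emph{Information and Control}, 36(2), 1978.

\bibitem[Hardt and Ullman(2014)]{HU14}
M.~Hardt and J.~Ullman. Preventing false discovery in interactive data analysis is hard. In \emph{FOCS}, 2014.

\bibitem[Hardt and Woodruff(2013)]{HW13}
M.~Hardt and D.~P. Woodruff. How robust are linear sketches to adaptive inputs? In \emph{STOC}, 2013.

\bibitem[Hassidim et~al.(2020)]{HKMMS20}
A.~Hassidim, H.~Kaplan, Y.~Mansour, Y.~Matias, and U.~Stemmer. Adversarially robust streaming algorithms via differential privacy. In \emph{NeurIPS}, 2020.

\bibitem[Kahn et~al.(1988)]{KKL88}
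J.~Kahn, G.~Kalai, and N.~Linial. The influence of variables on Boolean functions. In \emph{FOCS}, 1988.

\bibitem[Kaplan et~al.(2021)]{KMNS21}
H.~Kaplan, Y.~Mansour, K.~Nissim, and U.~Stemmer. Separating adaptive streaming from oblivious streaming using the bounded storage model. In \emph{CRYPTO}, 2021.

\bibitem[Kushilevitz et~al.(2000)]{KOR00}
E.~Kushilevitz, R.~Ostrovsky, and Y.~Rabani. Efficient search for approximate nearest neighbor in high dimensional spaces. \emph{SIAM J. Comput.}, 30(2), 2000.

\bibitem[O'Donnell(2014)]{ODonnell14}
R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[Steinke and Ullman(2015)]{SU15}
T.~Steinke and J.~Ullman. Interactive fingerprinting codes and the hardness of preventing false discovery. In \emph{COLT}, 2015.

\bibitem[Tardos(2003)]{Tardos03}
G.~Tardos. Optimal probabilistic fingerprint codes. In \emph{STOC}, 2003.

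\bibitem[Vadhan and Wang(2021)]{VW21}
S.~Vadhan and T.~Wang. Concurrent composition of differential privacy. In \emph{TCC}, 2021.

\bibitem[Verbin and Yu(2011)]{VY11}
E.~Verbin and W.~Yu. The streaming complexity of cycle counting, sorting by reversals, and other problems. In \emph{SODA}, 2011.

\bibitem[Zinkevich(2003)]{Zinkevich03}
M.~Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. In \emph{ICML}, 2003.

\end{thebibliography}

\appendix

\section{Analysis of the Attack}\label{app:attack}

Sections~\ref{app:light}--\ref{app:game} prove Lemma~\ref{lem:game} and assume its hypotheses. Section~\ref{app:card} proves Lemma~\ref{lem:card}. We fix the responder's random string, so the responder is deterministic. Note that $X$, $S$ and the sequence $(J_1,\dots,J_r)$ are mutually independent, and that at least $T/2$ sets are unused in every round.

\subsection{Light keys}\label{app:light}

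Let $\gamma=4k/(\kappa n)$. The hypotheses give
\begin{equation}\label{eq:params}
\gamma\ge\frac1n,\qquad \gamma T\ge2tn,\qquad n(17\gamma)^t=\kappa^t\,\frac{(68k/\kappa^2)^t}{n^{t-1}}\le\kappa^2 .
\end{equation}
For $x\in S$ define
\[
\mathcal C_x=\big(S,\ \sigma,\ (X_{x'})_{x'\in S\setminus\{x\}}\big),\qquad f_x(y)=2^T\,\Pr[X_x=y\mid\mathcal C_x].
\]
The key $x$ is \emph{light} if $f_x(X_x)\le2^{\gamma T}$. Let $L\subseteq S$ be the set of light keys. It is a function of $(X,S)$, and the attacker does not need to know it.

\begin{lemma}[Most keys are light]\label{lem:heavy}
$\Pr[|L|<n/2]\le\kappa$.
\end{lemma}
\begin{proof}
We use the averaging argument behind the inequalities of \citet{Han78}. For $1\le i\le2n$, let $I_i$ be the average of
\[
T-\Ent(X_{x_i}\mid\sigma,X_{x_1},\dots,X_{x_{i-1}})
\]
over all orderings $(x_1,\dots,x_{2n})$ of the keys, where $\Ent$ is Shannon entropy. By symmetry, and because conditioning does not increase entropy, $0\le I_1\le\dots\le I_{2n}$. By the chain rule, $\sum_iI_i=2nT-\Ent(X\mid\sigma)=\Ent(\sigma)\le kT$. Since $S$ is independent of $X$,
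\[
\E\sum_{x\in S}\log f_x(X_x)=nI_n\le kT .
\]
Given $\mathcal C_x$, the negative part of $\log f_x(X_x)$ has expectation $2^{-T}\sum_{y:f_x(y)<1}f_x(y)\log(1/f_x(y))\le1$. The positive parts therefore have expected sum at most $kT+n\le2kT$. Each key that is not light contributes more than $\gamma T$ to this sum. Hence $\E|S\setminus L|\le2k/\gamma=\kappa n/2$, and Markov's inequality completes the proof.
\end{proof}

The next lemma shows that the parities of a light key remain hard to predict, even if the entries used in earlier rounds are revealed. Let $R_j=J_1\cup\dots\cup J_{j-1}$. For $x\in S$ define
\[
\mathcal E_{j,x}=\big(\mathcal C_x,\ \one[x\in L],\ J_1,\dots,J_j,\ (X_{i,x})_{i\in R_j}\big),\qquad c_{j,x}=\E[W_{j,x}\mid\mathcal E_{j,x}].
\]

\begin{lemma}[Parities of light keys]\label{lem:parity}
In every round, $\E\sum_{x\in L}c_{j,x}^2\le\kappa^2$.
\end{lemma}
\begin{proof}
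Fix $S$ and $x\in S$, and condition on $\mathcal C_x$ and $J_1,\dots,J_{j-1}$. Write $R=R_j$ and $Q=[T]\setminus R$. The group $J_j$ is a uniform $t$-subset of $Q$, independent of $X_x$.

Let $\mu(y)$ be the conditional probability that $X_x=y$ and $x$ is light. By the definition of lightness, $\mu(y)\le2^{\gamma T-T}$. Let $\mu_R$ be the marginal of $\mu$ on the coordinates in $R$. The strings $z\in\{\pm1\}^R$ with $\mu_R(z)<2^{-|R|-\gamma T}$ have total mass at most $2^{-\gamma T}$. On these strings we use $c_{j,x}^2\le1$.

Take any other $z$. Given that $x$ is light and its column equals $z$ on $R$, the remaining entries have density
\[
f(y_Q)=2^{|Q|}\,\mu(z,y_Q)/\mu_R(z)\le2^{2\gamma T}
\]
with respect to the uniform distribution. On this event $c_{j,x}=\hat f(J_j)$. There are at least $(T/(2t))^t$ choices of $J_j$. Lemma~\ref{lem:level}, with $d=2\gamma T\ge t$, gives
\[
\E_{J_j}\hat f(J_j)^2\le\frac{(8\gamma T/t)^t}{(T/(2t))^t}=(16\gamma)^t .
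\]
By \eqref{eq:params}, $2^{-\gamma T}\le n^{-t}\le\gamma^t$. The conditional expectation of $\one[x\in L]\,c_{j,x}^2$ is thus at most $(16\gamma)^t+\gamma^t\le(17\gamma)^t$. Sum over $x\in S$ and apply \eqref{eq:params} again.
\end{proof}

\subsection{Scores of light keys}

The denominator in the definition of $g_{j,x}$ is at least $1-|\theta_j|$. Hence
\begin{equation}\label{eq:gbound}
|g_{j,x}|\le\tfrac12 .
\end{equation}

\begin{lemma}[Light keys have small total scores]\label{lem:scores}
$\displaystyle \E\sum_{x\in L}\Big|\sum_{j=1}^rg_{j,x}\Big|\le\frac{n\sqrt r}2+\kappa r$.
\end{lemma}
\begin{proof}
\emph{One round.} Condition on $X$, $S$, the earlier rounds, $J_j$ and $\theta_j$. The map $\pi_j$ is then fixed. The signs $V_{j,x}$ are independent, with means $v_{j,x}=\theta_ju_{j,x}W_{j,x}\in[-\frac12,\frac12]$. Put
\[
Y_x=\frac{V_{j,x}}{1+v_{j,x}V_{j,x}},\qquad\text{so that}\qquad g_{j,x}=(\tfrac12-|\theta_j|)\,a_jY_x\,W_{j,x}.
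\]
Let $d_{j,x}$ be the conditional expectation of $(\frac12-|\theta_j|)a_jY_x$. Then $g_{j,x}$ has conditional expectation $d_{j,x}W_{j,x}$. The $Y_x$ are independent, with mean zero and variance $1/(1-v_{j,x}^2)\le4/3$. Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum_{x\in S}d_{j,x}^2\le\tfrac14\cdot\tfrac43\le1 .
\end{equation}
Averaging over $V_{j,x}$ first, we also obtain
\begin{equation}\label{eq:deriv}
d_{j,x}=\tfrac12(\tfrac12-|\theta_j|)\ \E\big[\pi_j(V_j^{x\to+1})-\pi_j(V_j^{x\to-1})\big],
\end{equation}
where the superscript overwrites coordinate $x$ and the expectation is over the other coordinates.

\emph{A filtration for each key.} Realize the signs by independent uniform variables $\xi_{j,x}\in[0,1]$, with $V_{j,x}=+1$ exactly when $\xi_{j,x}\le(1+v_{j,x})/2$. Fix $S$ and $x\in S$. Let $\mathcal G_{j,x}$ consist of $\mathcal E_{j,x}$, the values $\theta_1,\dots,\theta_j$, and all the $\xi$ variables of the rounds before $j$. This information increases with $j$, and it has three properties.
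\begin{enumerate}
\item It determines $V_{j'}$, $a_{j'}$ and $g_{j'}$ for all $j'<j$, and hence also $u_j$ and $\pi_j$. This follows by induction on $j'$. Indeed, it determines $\sigma$ and the parities $W_{j',x'}$ for all $x'\in S$, while $v_{j',x'}=0$ for $x'\notin S$.
\item It determines $d_{j,x}$. By \eqref{eq:deriv}, this quantity depends only on $\pi_j$, $\theta_j$ and the means $v_{j,x'}$ with $x'\ne x$.
\item $\E[W_{j,x}\mid\mathcal G_{j,x}]=c_{j,x}$, because the $\theta$ and $\xi$ variables are independent of $(X,S,J_1,\dots,J_r)$.
\end{enumerate}
It follows that $\E[g_{j,x}\mid\mathcal G_{j,x}]=d_{j,x}c_{j,x}$. The terms $g_{j,x}-d_{j,x}c_{j,x}$ are therefore martingale differences, each with second moment at most $1/4$ by \eqref{eq:gbound}. Their sum $M_x$ satisfies $\E[\,|M_x|\mid S]\le\sqrt r/2$.

\emph{Summing over keys.} By the Cauchy--Schwarz inequality and \eqref{eq:bessel},
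\[
\sum_{x\in L}\Big|\sum_jg_{j,x}\Big|\le\sum_{x\in S}|M_x|+\sum_j\sum_{x\in L}|d_{j,x}c_{j,x}|\le\sum_{x\in S}|M_x|+\sum_j\Big(\sum_{x\in L}c_{j,x}^2\Big)^{1/2}.
\]
Take expectations, and apply Jensen's inequality and Lemma~\ref{lem:parity}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:game}}\label{app:game}

We first relate the scores to $\Adv$ by the usual fingerprinting calculation.

\begin{lemma}[Fingerprinting identity]\label{lem:fp}
$\displaystyle \E\Big|r\cdot\Adv-\sum_j\langle u_j,g_j\rangle\Big|\le\frac{n\sqrt r}2$.
\end{lemma}
\begin{proof}
Condition on $X$, $S$, the earlier rounds and $J_j$. Let $F(\theta)$ be the mean of $a_j$ when $\theta_j=\theta$. The sign vector $B_j$ takes the value $b$ with probability $\prod_x(1+\theta u_{j,x}b_x)/2$. Differentiating this product gives
\[
F'(\theta)=\E\Big[a_j\sum_{x\in S}\frac{u_{j,x}B_{j,x}}{1+\theta u_{j,x}B_{j,x}}\ \Big|\ \theta_j=\theta\Big].
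\]
Under the same conditioning, integration by parts gives
\[
\E\langle u_j,g_j\rangle=\int_{-1/2}^{1/2}(\tfrac12-|\theta|)F'(\theta)\,d\theta=\int_{-1/2}^{1/2}\sgn(\theta)F(\theta)\,d\theta=\E[a_j\sgn\theta_j].
\]
So the terms $a_j\sgn\theta_j-\langle u_j,g_j\rangle$ are martingale differences. By \eqref{eq:gbound}, each has absolute value at most $1+n/4\le n/2$. Their sum has second moment at most $rn^2/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:game}]
Suppose $|L|\ge n/2$, and let $u^*\in\mathcal K$ be the indicator vector of $n/2$ light keys. Projection onto $\mathcal K$ does not increase the distance to $u^*$, so
\[
\|u_{j+1}-u^*\|^2\le\|u_j-u^*\|^2-\frac2{\sqrt r}\langle u_j-u^*,g_j\rangle+\frac{\|g_j\|^2}r .
\]
Sum over $j$, using $\|u_1-u^*\|^2=n/4$ and $\|g_j\|^2\le n/4$. In every such execution,
\[
\sum_j\langle u_j,g_j\rangle\le\frac{n\sqrt r}4+\sum_j\langle u^*,g_j\rangle\le\frac{n\sqrt r}4+\sum_{x\in L}\Big|\sum_jg_{j,x}\Big| .
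\]
When $|L|<n/2$ we use $\Adv\le1$. Lemmas~\ref{lem:heavy}, \ref{lem:scores} and~\ref{lem:fp} now give
\[
\E[\max\{\Adv,0\}]\le\kappa+\Big(\frac12+\frac14+\frac12\Big)\frac n{\sqrt r}+\kappa\le3\kappa .\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:card}}\label{app:card}

The vector $u_j$ depends on the responses, and through them on the sets that have not yet been merged. We therefore need a concentration bound that allows dependent coefficients. Write $X_{J,x}=(X_{i,x})_{i\in J}$.

\begin{lemma}[Random groups are balanced]\label{lem:balance}
Assume $t\le n$, $r\ge4n^2$ and $T\ge2tr$. Let $\psi:\{\pm1\}^t\to[-1,1]$ be symmetric with mean zero. Let $w\in[0,1]^{2n}$ be determined by $X$, $S$, $\theta_j$ and the rounds before $j$. Then
\[
\E\Big(\sum_xw_x\psi(X_{J_j,x})\Big)^2\le2\sqrt3\,n^{3/2}.
\]
\end{lemma}
\begin{proof}
Fix $J_1,\dots,J_{j-1}$; the matrix $X$ remains uniform. Define $\Gamma_{x,x'}=\E_J[\psi(X_{J,x})\psi(X_{J,x'})]$, where $J$ is a uniform group of $t$ unused sets. Given everything that determines $w$, the group $J_j$ is still uniform. The expectation in the lemma therefore equals $\E[w^\top\Gamma w]$, which is at most $2n\,\E\|\Gamma\|_F$.

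For $x\ne x'$, expand $\Gamma_{x,x'}^2$ as an average over two independent groups $J,J'$. When the groups are disjoint, the four factors are independent and have mean zero. Hence $\E\Gamma_{x,x'}^2\le\Pr[J\cap J'\ne\emptyset]\le2t^2/T\le t/r$. Including the diagonal, $\E\|\Gamma\|_F^2\le2n+4n^2t/r\le3n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:card}]
Let $z_x$ indicate that $X_{i,x}=+1$ for all $i\in J_j$. When $z_x=1$ we have $V_{j,x}=B_{j,x}$. The number of missing keys is therefore
\begin{align*}
2n-|U_j|&=\sum_xz_x\frac{1+B_{j,x}}2\\
&=2^{-t}n\Big(1+\frac{\theta_j}4\Big)+\sum_x(z_x-2^{-t})\frac{1+\theta_ju_{j,x}}2+\sum_xz_x\frac{B_{j,x}-\theta_ju_{j,x}}2 ,
\end{align*}
where we used $\sum_xu_{j,x}=n/2$. By Lemma~\ref{lem:balance}, the first sum in the last line has second moment at most $2\sqrt3\,n^{3/2}$. Given everything drawn before $B_j$, the second sum has mean zero and variance at most $n/2$. Thus $\E\Delta_j^2\le2\sqrt3\,n^{3/2}+n/2\le4n^{3/2}$.
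\end{proof}

\begin{remark}[Other frequency statistics]\label{rem:moments}
Treat the sets as multisets, and suppose the task is to estimate $\sum_xG(m_x)$, where $m_x$ is the multiplicity of $x$. If $x$ lies in $i$ of the $t$ merged sets, the conditional mean of its contribution is
\[
\frac{G(i)+G(i+1)}2+\theta_ju_{j,x}(-1)^i\,\frac{G(i)-G(i+1)}2 .
\]
Apply Lemma~\ref{lem:balance} to both terms after centering and scaling. For fixed $G$ and $t$, the statistic equals $b_0n+b_1n\theta_j$ up to an error of second moment $O(n^{3/2})$. Here $b_0$ is a constant and $b_1=2^{-t-2}\sum_{i=0}^{t+1}(-1)^i\binom{t+1}iG(i)$. Whenever $b_1\ne0$, thresholding at $b_0n$ proves Theorem~\ref{thm:attack} with the error and the constants depending on $G$ and $t$. This includes every frequency moment $G(m)=m^q$ with $q>0$ not an integer, because the derivative $G^{(t+1)}$ then has a fixed nonzero sign on $(0,\infty)$.
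\end{remark}

\section{Analysis of the Data Structure}\label{app:upper}

This appendix proves Theorem~\ref{thm:upper}. We fix the attacker's coins, and we assume that it respects the limits $t$ and $r$ whatever responses it receives. The \emph{transcript} is the sequence of answers of all calls to tests. It determines the operations, the estimates, and the input of each call. We number the tests $1,\dots,K$ in order of first use.

\subsection{Privacy of the seeds}

\begin{lemma}[Fresh lists]\label{lem:fresh}
For fixed seeds, the distribution of the transcript is unchanged if each test instead draws an independent list that includes each $y\in[P]$ independently with probability $p$.
\end{lemma}
\begin{proof}
Consider the level-$\ell$ test of a set of weight $w$. Its list is the intersection of the initial lists $\Sigma^{w,\ell}$ of $w$ original sets. The sets that descend from one original set have strictly increasing weights, so no other test reads any of these $w$ lists. Unread lists determine what is stored, but they do not affect any answer. We may therefore expose the $w$ lists when the test is first called. Their intersection includes each $y$ independently with probability $(p^{1/w})^w=p$.
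\end{proof}

We analyze accuracy in this equivalent process, in which the tests have independent coins. It is also the process run by the variant for $t>\log T$.

\begin{lemma}[Privacy]\label{lem:privacy}
The transcript is $(1/200,\,2e^{-s/200})$-differentially private in $(h_1,\dots,h_P)$. This remains true if one test is replaced by a test that always answers ``below''.
\end{lemma}
\begin{proof}
Let $h$ and $h'$ differ only in position $y$. For a partial transcript, let $q_i(h)$ be the probability that test $i$, run alone on the inputs it has received, gives the answers it has given. The partial transcript has probability $\prod_iq_i(h)$.

\emph{One test.} Changing every count in a test by at most $1$ changes the probability of any answer sequence by a factor of at most $e$. This is the usual AboveThreshold bound: shift $\nu_0$ by $1$, and shift the noise of the ``above'' call, if there is one, by $2$. Let $q$ be the probability of the answers given that the list omits $y$. It is the same for $h$ and $h'$. Both $q_i(h)$ and $q_i(h')$ lie between $(1-p)q$ and $(1-p+ep)q$. With $\alpha=4p$, it follows that
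\[
Z_i:=q_i(h)/q_i(h')\in[e^{-\alpha},e^{\alpha}].
\]
For a test that is unused or always answers ``below'', $Z_i=1$.

\emph{All tests.} Under $h'$, each call changes only one ratio $Z_i$, and it preserves the conditional mean of that ratio. Let $\phi$ be the affine function that agrees with $z\mapsto z^s$ at $e^{-\alpha}$ and $e^\alpha$. Then $\prod_{i\le K}\phi(Z_i)$ is a martingale under $h'$. By convexity it is at least $Z^s$, where $Z=\prod_iZ_i$ is the likelihood ratio of the transcript.

We have $\phi(1)=\E e^{s\zeta}$, where $\zeta\in\{\pm\alpha\}$ is the random variable with $\E e^\zeta=1$. Since $\E\zeta\le0$, Hoeffding's lemma gives $\phi(1)\le e^{s^2\alpha^2/2}$. For the complete transcript,
\[
\E_hZ^{s-1}=\E_{h'}Z^s\le\phi(1)^K\le e^{Ks^2\alpha^2/2}\le e^{1/2}.
\]
By Markov's inequality, $\Pr_h[Z>e^{1/200}]\le e^{1/2-(s-1)/200}\le2e^{-s/200}$. This implies the stated privacy.
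\end{proof}

\subsection{Accuracy and memory}

Call an answer of $\textsc{Test}(U,\ell)$ \emph{valid} if it is ``above'' and $A_\ell\le(1+\beta)|U|$, or it is ``below'' and $A_\ell>(1-\beta)|U|$.

\begin{lemma}[All answers are valid]\label{lem:valid}
Except with probability $Kr\,e^{-\Omega(s)}$, every answer of every test is valid.
\end{lemma}
\begin{proof}
Each test is called at most $r$ times. Fix a test number $i\le K$ and a call number $c\le r$. Consider a modified execution, with the same seeds and coins, in which test $i$ always answers ``below''. Let $U$ be the input to its $c$th call, or the empty set if there is no such call. If the real execution makes a $c$th call to test $i$, then all earlier answers of that test were ``below''. The two executions agree up to that call, so its input is $U$.

Call a seed $h$ \emph{bad} if $|\est_h(U)-|U||>\beta|U|$, and \emph{good} otherwise. The set $U$ is a function of the modified transcript, which is private by Lemma~\ref{lem:privacy}. Since $P\ge4s^2$ and $s$ is large, Lemma~\ref{lem:gen} applies. Together with Lemma~\ref{lem:base}, it shows that at most a fraction $0.01+18/200=0.1$ of the pool is bad, except with probability $e^{-\Omega(s)}$.

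The list and the noise of test $i$ are independent of the seeds and of the modified execution. By Chernoff bounds, except with probability $e^{-\Omega(s)}$, the list holds at least $0.8s$ good seeds and at most $0.2s$ bad seeds. With the same bound on failure, $\nu_0$ and the noise of the $c$th call have absolute value at most $0.1s$.

Assume these events. If $A_\ell\le(1-\beta)|U|$, the count is at least $0.8s$ and the real test answers ``above''. If $A_\ell>(1+\beta)|U|$, the count is at most $0.2s$ and it answers ``below''. In the remaining case both answers are valid. Take a union bound over $i$ and $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Suppose all answers are valid, and that $\textsc{Estimate}(U)$ returns $A_\ell$ for a nonempty set $U$. Either the level-$\ell$ test has just answered ``below'', or $\ell=\Lambda$ and $A_\ell\ge N$. In both cases $A_\ell>(1-\beta)|U|$. If $\ell=0$, then $A_\ell=1\le|U|$. Otherwise the test at level $\ell-1$ answered ``above'' for some subset of $U$, so $A_\ell\le(1+\beta)^2|U|\le(1+\epsilon)|U|$. The estimate is therefore accurate.

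For the memory bound, first let $t\le\log T$. Lists only shrink, and their initial total length has expectation at most
\[
Tt\Lambda\cdot Pp^{1/t}=Tt\Lambda s\big(4s\lceil\sqrt K\rceil\big)^{1-1/t}=\tilde O\big(T\cdot\min\{T,r\}^{\frac12-\frac1{2t}}\big).
\]
The length exceeds $2Tt\Lambda Pp^{1/t}$ with probability $e^{-\Omega(s)}$. Each list entry holds an index and a base sketch, which take $\tilde O(1)$ bits. Each set also stores its weight, its level, an emptiness flag and one value $\nu_0$. The seeds take $\tilde O(\sqrt T)$ bits. When $t>\log T$, the variant uses $\tilde O(TP)$ bits. This meets the same bound, because $\min\{T,r\}^{1/(2t)}\le\sqrt2$.

To make the memory bound hold always, abort if the lists are too long or if some $|\nu_0|$ exceeds $s$. The total failure probability is at most $Kr\,e^{-\Omega(s)}$, which is at most $\delta$ when the constant $C$ in the definition of $s$ is large enough.
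\end{proof}

\end{document}
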